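\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktoc=page]{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\res}{\operatorname{res}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
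\numberwithin{equation}{section}

\begin{document}

\title[Equivariant Virasoro constraints and mirror symmetry]
{Equivariant Virasoro constraints and all genus mirror symmetry
in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find explicit Virasoro constraints for the equivariant Gromov--Witten
theory of a variety with a $\bC^*$-action, and we prove them whenever the
fixed locus satisfies the usual Virasoro constraints. When the fixed points
are isolated, they form a topological recursion which determines all genera.
We deduce an all genus open and descendant mirror theorem for projective toric
manifolds of any dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Historical background and motivation}

\subsubsection{All genus mirror symmetry from a mirror curve}
When the mirror of a target reduces to a curve, the Chekhov--Eynard--Orantin
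recursion \cite{EO07} supplies a B-model in all genera. For toric Calabi--Yau
threefolds this is the Remodeling Conjecture \cite{BKMP}, proved in
\cite{EO15,FLZ20}. For $\bP^1$ it was proved in \cite{DOSS}, and equivariantly
in \cite{FLZ17}. Yu--Zong \cite{YZ} treated the open sector of $\bP^1$, and
Lan--Yu--Zong \cite{LYZ} treated that of footballs. In all these theorems the
recursion is written down from explicit global data.

These results do not reach targets such as equivariant $\bP^2$, flag varieties
or Hilbert schemes of points. For such targets one has Givental's formula
\cite{Gi01,Te}, which can be rewritten as a recursion on formal discs
\cite{DOSS,Mi}; see also \cite{XZ}. That recursion is local, and its input is
the entire $R$-matrix. It is unavailable when the theory is not semisimple.

\subsubsection{Virasoro constraints}
Topological recursion solves a system of quadratic loop equations, which are
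Virasoro constraints. In the non-equivariant theory, explicit Virasoro
constraints in every dimension were conjectured by Eguchi--Hori--Xiong and Katz
\cite{EHX}. They are theorems for a point \cite{Ko}, for curves \cite{OP}, and
for generically semisimple quantum cohomology \cite{Gi01,Te}. A proof for all
smooth projective varieties has been announced in \cite{LW}, whose authors
state that they have not yet verified it.

The Virasoro operators are built from the grading. In the equivariant theory
the grading differentiates the equivariant parameter $\lambda$, so the
construction breaks down. Equivariant methods have nevertheless been used to
prove non-equivariant constraints for toric bundles \cite{CGT} and projective
bundles \cite{OA}. The latter paper removes $\lambda\partial_\lambda$ by
subtracting a logarithm of the shift operator on each of its spectral blocks.
For Hodge integrals one can conjugate the usual operators, as in \cite{Wa}. For
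special cubic Hodge integrals, it was found in \cite{DLYZ,LYZZ} that
exponentially weighted sums of the conjugated operators become explicit.
Related Ward identities for the topological vertex appear in \cite{ADKMV}.

\subsubsection{Loop equations in arbitrary dimension}
We show that explicit global loop equations exist in every dimension, and that
no mirror curve is needed to state them. The mechanism is as follows. A shift
operator translates $s=\lambda/z$ by an integer $\nu$, at the price of changing
$\lambda$. The grading restores $\lambda$ and does not change $s$. Hence the
integer translations of $s$ act on the equivariant theory at fixed $\lambda$.
Our constraints are indexed by these translations.

The proof applies the resummation idea of \cite{DLYZ,LYZZ} to each fixed
component. We transport the result to the whole target by a higher genus form
of the localization argument of Givental and Brown \cite{Gi98,Br}. We then use
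the shift operators of \cite{BMO,Ir} to show that the poles coming from
different fixed components cancel.

\subsection{Main Results}\label{sec:main}
Let $T=\bC^*$ act on a smooth connected variety $X$ of dimension $d$. We assume
throughout that $X$ has an equivariant projective morphism to a representation
$V$ of $T$ with $V^T=0$. This includes all projective $X$. For a generic
circle, it also includes semi-projective toric manifolds and Hilbert schemes of
points of $\bC^2$.

We set $\lambda=1$ and identify the equivariant cohomology of $X$ with
$H=H^*(X^T;\bC)$. Let $F_{g,n}(s_1,\dots,s_n)\in H^{\otimes n}$ be the genus
$g$ generating function with insertions $1/(1-s_i\psi_i)$ (see Section
\ref{sec:desc}). Write $\bs=(s_1,\dots,s_n)$ and
\begin{equation}\label{eqn:U}
U_{g,n}(s,s';\bs)=F_{g-1,n+2}(s,s',\bs)
+\!\!\sum_{\substack{g_1+g_2=g\\ I\sqcup J=\{1,\dots,n\}}}\!\!
F_{g_1,|I|+1}(s,s_I)\otimes F_{g_2,|J|+1}(s',s_J).
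\end{equation}
For $\nu\in\bZ$ put $r=1-\nu/s$, and define an operator on $H$ by
\begin{equation}\label{eqn:K}
K_\nu(s)=s\,Q^{\nu\sigma}A_\nu(s)\,r^{\nu\kappa-sc}\,r^{\frac{d+1}{2}-P},
\qquad
A_\nu(s)=\prod_{x}\prod_{k=1}^{\nu w}\Big(x-\frac ks\Big)^{-1}.
\end{equation}
Here $x$ runs over the equivariant Chern roots of the normal bundle of $X^T$,
and $w$ is the weight of $x$. Further, $\kappa=\sum w$, $c=c_1^T(X)$, $P$ is
the Hodge degree, and $Q^{\sigma}$ is a Novikov monomial attached to each fixed
component (see Section \ref{sec:geom}). Thus $K_\nu$ depends only on classical
data. We write $K_\nu[a\otimes b]=(a,K_\nu b)$ for the contraction of the
tensor slots belonging to $s$ and $s'$. We write $K_\nu^{(i)}$ for the action
on the slot belonging to $s_i$.

\begin{theorem}[equivariant Virasoro constraints; see also Theorem
\ref{thm:loop}]\label{thm:A}
Suppose that each component of $X^T$ satisfies the non-equivariant Virasoro
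constraints. Then for all $g,n\geq0$ and all integers $\nu\neq0$,
\begin{multline}\label{eqn:main}
\sum_{i=1}^nK_\nu^{(i)}(-s_i)\,F_{g,n}(s_1,\dots,s_i+\nu,\dots,s_n)\\
+\frac{1}{4\pi\ii}\oint_{[0,\nu]}K_\nu(s)\big[U_{g,n}(s,\nu-s;\bs)\big]\,ds=0 .
\end{multline}
The contour encircles the segment $[0,\nu]$ and none of the points
$-s_i,\ \nu+s_i$. The operators $(\cL_\nu f)(s)=K_\nu(-s)f(s+\nu)$ satisfy
$[\cL_\mu,\cL_\nu]=(\nu-\mu)\cL_{\mu+\nu}$ for all $\mu,\nu\in\bZ$.
\end{theorem}

The hypothesis is known if each fixed component is a point, a curve, or has
generically semisimple quantum cohomology. It always holds if \cite{LW} is
correct. The one-dimensional orbits need not be isolated, and the theory of $X$
need not be semisimple.

\begin{theorem}[topological recursion; see also Theorem \ref{thm:TR}]
\label{thm:B}
If $X^T$ is finite, the equations \eqref{eqn:main} determine every $F_{g,n}$
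from the genus zero two-point function. The ancestor form of $F_{g,n+1}$ is the
unique solution of the square linear system given by the equations with
$1\leq\nu\leq|X^T|(3g-1+n)$.
\end{theorem}

Now let $X$ be a projective toric manifold, and let $T$ act through a generic
primitive cocharacter $v$. Let $W(y)$ be the mirror Laurent polynomial on
$(\bC^*)^d$. In Section \ref{sec:Bmodel} we define B-model correlators
$\check\omega_{g,n}$ by loop equations which involve only the periods of
$e^{sW}y^{-sv}$. Let $N_{g,\vec\mu}$ be the generating function of equivariant
open invariants of a moment torus fibre with boundary classes
$\mu_1v,\dots,\mu_nv$ (see Section \ref{sec:open}).

\begin{theorem}[all genus mirror symmetry; see also Theorem \ref{thm:mirror}]
\label{thm:C}
The B-model loop equations have a unique solution. Under the mirror map, its
periods over Hankel cycles give all equivariant descendant invariants of $X$.
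Its periods over the compact torus give the open invariants: for $2g-2+n>0$,
\[
N_{g,\vec\mu}=\oint\cdots\oint\check\omega_{g,n}\big|_{s_i=\mu_i}
\prod_{i=1}^n e^{\mu_iW(y_i)}\,y_i^{-\mu_iv}\,\frac{dy_i}{(2\pi\ii)^dy_i}.
\]
\end{theorem}

We treat manifolds only, and do not carry out the extension to orbifolds. As in
\cite{LYZ}, the open invariants are defined by the contribution of the fixed
locus. We do not construct virtual classes for bordered maps.

\section{Equivariant closed Gromov--Witten theory}

\subsection{Geometry of the fixed locus}\label{sec:geom}
The components $Z$ of $X^T$ are smooth and projective. Let $d_Z=\dim Z$ and let
$N_Z$ be the normal bundle. By homogeneity, setting $\lambda=1$ loses no
information. The pairing on $H=\bigoplus_ZH^*(Z)$ is
\[
(a,b)=\sum_Z\int_Z\frac{ab}{e_T(N_Z)},
\]
and $\Delta\in H\otimes H$ denotes its inverse. Odd classes obey the Koszul
sign rule.

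We write the equivariant Chern roots of $N_Z$ as $x=w+\rho$, with
$w\in\bZ\setminus\{0\}$ and $\rho$ nilpotent. Put $\kappa_Z=\sum w$. Then
$c|_Z=\kappa_Z+\bar c$, where $\bar c=c_1(Z)+\sum\rho$. The operator $P$ acts on
$H^{p,q}(Z)$ by $p$.

We record curve classes by their images in $H_2^T(X;\bQ)$. Define
$\sigma_Z\in H_2^T(X;\bQ)$ by requiring that $D\in H^2_T(X)$ restrict to
$\langle D,\sigma_Z\rangle\lambda$ at a point of $Z$. In \eqref{eqn:K}, $\kappa$
and $Q^{\sigma}$ act on $H^*(Z)$ by $\kappa_Z$ and $Q^{\sigma_Z}$. For $m<0$ we
use the convention $\prod_{k=1}^mf(k)=\prod_{k=m+1}^0f(k)^{-1}$. Powers of $r$
use the principal logarithm. Hence $K_\nu(s)$ is holomorphic on
$\bC\setminus[0,\nu]$ and meromorphic at infinity.

\subsection{Descendant invariants}\label{sec:desc}
Let $\tau\in H$ be a formal variable. For $n\geq1$ define $F_{g,n}$ by
\[
\big(F_{g,n}(\bs),a_1\otimes\cdots\otimes a_n\big)=
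\sum_{\beta,l}\frac{Q^\beta}{l!}
\Big\langle\frac{a_1}{1-s_1\psi_1},\dots,\frac{a_n}{1-s_n\psi_n},
\tau^l\Big\rangle^{X,T}_{g,n+l,\beta}.
\]
The unstable terms are $s_1^{-2}1+s_1^{-1}\tau$ in $F_{0,1}$ and
$\Delta/(s_1+s_2)$ in $F_{0,2}$. We set $F_{-1,n}=0$. The invariants are defined
by virtual localization \cite{GP}, which shows that each coefficient of
$F_{g,n}$ is a rational function of $\bs$. All statements below are read
coefficientwise in $Q$ and $\tau$.

We write $\res f$ for the coefficient of $s^{-1}$ in the expansion of $f$ at
$s=\infty$. It equals $\frac1{2\pi\ii}\oint f\,ds$ over a large circle.

\subsection{The $\cS$-operator and ancestors}
Define $\cS(s)$ by $(\cS(s)a,b)=s\,(F_{0,2}(0,s),a\otimes b)$. This is the usual
fundamental solution at $z=1/s$, and $\cS(s)=1+O(s)$. For $a\in H$ and
$D\in H^2_T(X)$ it satisfies (see \cite[Section 2]{Ir})
\begin{equation}\label{eqn:QDE}
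\partial_a\cS=s\,\cS\circ(a\star),\qquad
(\partial^Q_D+sD)\cS=s\,\cS\circ(D\star),\qquad
\big(\cS(s)\otimes\cS(-s)\big)\Delta=\Delta .
\end{equation}
Here $\partial_a$ differentiates in $\tau$, and
$\partial_D^QQ^\beta=\langle D,\beta\rangle Q^\beta$.

The descendant/ancestor relation of Kontsevich--Manin \cite{KM}, in the form of
\cite[Appendix 2]{CG}, gives
\begin{equation}\label{eqn:KM}
F_{g,n}(\bs)=\big(\cS(s_1)\otimes\cdots\otimes\cS(s_n)\big)\,\omega_{g,n}(\bs).
\end{equation}
Here $\omega_{0,1}=s_1^{-2}1$ and $\omega_{0,2}=\Delta/(s_1+s_2)$. For
$2g-2+n>0$, the tensor $\omega_{g,n}$ is defined like $F_{g,n}$, but with the
classes $\psi_i$ pulled back from $\overline{\mathcal M}_{g,n}$. In particular
it is a polynomial in $\bs$ of degree at most $3g-3+n$.

\section{Equivariant Virasoro constraints}

\subsection{The kernel as a resummation}
Fix a component $Z$. We recall the loop space form of its Virasoro constraints
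\cite{Gi01}, \cite[Section 1]{CGT}. Let $\zeta$ be Givental's loop variable, and
put
\[
l_0=\zeta\partial_\zeta+P+\frac{1-d_Z}{2}+\frac{c_1(Z)}{\zeta},\qquad
l_{k-1}=\zeta^{-1}(\zeta l_0)^k\quad(k\geq0).
\]
These operators are infinitesimally symplectic. The constraints say that their
quantizations annihilate the total descendant potential of $Z$, after a
constant is added to $\hat l_0$. We use the coordinate $s=-1/\zeta$, in which
\[
\zeta l_0=\partial_s-\frac{P+(1-d_Z)/2}{s}+c_1(Z)=G_0\circ\partial_s\circ G_0^{-1},
\qquad G_0=s^{P+\frac{1-d_Z}{2}}s^{-c_1(Z)} .
\]

Let $b(y)=\exp\sum_{m\geq1}\frac{B_{2m}}{2m(2m-1)}y^{1-2m}$, where $B_{2m}$ are
the Bernoulli numbers. Fix a value of $\log w$ for each weight, and define
\[
\Theta=\prod_x\sqrt x\;e^{s(x\log x-x-w\log w+w)}\,b(sx),\qquad
G=\Theta G_0,\qquad \sD=G\circ\partial_s\circ G^{-1}.
\]
The operator $\Theta$ is symplectic from the loop space with the Poincar\'e
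pairing of $Z$ to the loop space with the pairing $(\ ,\ )$. So the operators
$s\sD^k=-\Theta\,l_{k-1}\Theta^{-1}$ are infinitesimally symplectic.

Write $\sD=\partial_s+B(s)$. The operator $P$ is a derivation of $H^*(Z)$, and
the coefficient of $s$ in $\log\Theta$ is nilpotent. Therefore $B$ is a power
series in $1/s$. Its coefficients do not lower the degree in $H^*(Z)$, and its
constant term raises the degree. We have
\[
(e^{\nu\sD}f)(s)=L_\nu(s)f(s+\nu),\qquad L_\nu(s)=G(s)G(s+\nu)^{-1}.
\]
Solving $\partial_\nu L_\nu(s)=L_\nu(s)B(s+\nu)$ by iteration shows that $L_\nu$
is a power series in $1/s$ whose coefficients are polynomials in $\nu$.

\begin{lma}\label{lma:kernel}
Let $C_Z=\prod_x(w/e)^w$. For $\nu\in\bZ$, the expansion of $K_\nu$ at infinity
is
\begin{equation}\label{eqn:KL}
K_\nu(s)|_Z=(Q^{\sigma_Z}/C_Z)^\nu\,(s-\nu)\,L_\nu(-s).
\end{equation}
Moreover $K_\nu(\nu-s)^*=-K_\nu(s)$, and
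$[\cL_\mu,\cL_\nu]=(\nu-\mu)\cL_{\mu+\nu}$.
\end{lma}

\begin{proof}
The Stirling series $\gamma(y)=y^{y+1/2}e^{-y}b(y)$ satisfies
$\gamma(y+1)=(y+1)\gamma(y)$. We have
$\Theta=C_Z^{-s}\prod_xs^{-sx-1/2}\gamma(sx)$. Since $s^P\rho\,s^{-P}=s\rho$,
\[
G(s)=s^{P+\frac{1-d}2}\,C_Z^{-s}\,s^{-s\kappa_Z-\bar c}\prod_x\gamma(sw+\rho).
\]
Put $r_+=1+\nu/s$. Each $\nu w$ is an integer, so
\begin{align*}
L_\nu(s)&=s^{P+\frac{1-d}2}\Big[C_Z^\nu\,s^{\nu\kappa_Z}
r_+^{(s+\nu)\kappa_Z+\bar c}\prod_x\prod_{k=1}^{\nu w}(sw+\rho+k)^{-1}\Big]
(s+\nu)^{-P-\frac{1-d}2}\\
&=C_Z^\nu\,A_\nu(-s)\,r_+^{\nu\kappa_Z+sc}\,r_+^{\frac{d-1}2-P}.
\end{align*}
Replacing $s$ by $-s$ and using $s-\nu=sr$ gives \eqref{eqn:KL}.

Let $\Omega$ be Givental's symplectic form, and let $f,h\in H^*(Z)[s^{\pm1}]$.
Substituting $\zeta=-1/s$, and then $s\mapsto-s$, gives
\begin{equation}\label{eqn:Omega}
\Omega\big(sf,\;s\,e^{\nu\sD}(sh)\big)
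=\pm\res\big(f(s),(s-\nu)L_\nu(-s)\,h(\nu-s)\big)
\end{equation}
with a universal sign. The right side is a polynomial in $\nu$, and the left
side is symmetric in $f$ and $h$. The substitution $s\mapsto\nu-s$ changes the
sign of $\res$. Since $f$ and $h$ are arbitrary, we obtain
$K_\nu(\nu-s)^*=-K_\nu(s)$.

Finally, \eqref{eqn:KL} says that
$\cL_\nu=-(Q^{\sigma_Z}/C_Z)^\nu\,e^{\nu\sD}\circ s$. The commutation relation
follows from $s\circ e^{\nu\sD}=e^{\nu\sD}\circ(s-\nu)$. These identities extend
from a neighbourhood of infinity by analytic continuation.
\end{proof}

\subsection{The twisted theory of a fixed component}
Consider the theory of $Z$ twisted by $e_T(R\pi_*f^*N_Z)^{-1}$. Define
$F^Z_{g,n}$ and $U^Z_{g,n}$ for this theory as above, with $\tau=0$. The
$\psi$-classes are now nilpotent. So each coefficient of $F^Z_{g,n}$ is a
polynomial, apart from the unstable terms.

\begin{prop}\label{prop:twisted}
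If $Z$ satisfies the Virasoro constraints, then for $g\geq0$, $n\geq1$,
$\nu\in\bZ$ and all $\bs\in\bC^n$,
\[
\res K_\nu(s)\big[U^Z_{g,n}(s,\nu-s;\bs)\big]=0 .
\]
\end{prop}

\begin{proof}
Let $\cD$ be the twisted total descendant potential. The quantum Riemann--Roch
theorem \cite[Theorem 1]{CG} says that $\cD$ is a scalar multiple of
$\hat\Theta$ applied to the untwisted potential. Quantization is a projective
representation. Hence $\cD^{-1}\,\widehat{s\sD^k}\,\cD$ is independent of the
descendant variables $\bt(\zeta)=\sum t^a_j\phi_a\zeta^j$, for every $k\geq0$.
The cited theorem is formal in $\lambda^{-1}$. However, each coefficient of the
last statement is a finite sum, so we may set $\lambda=1$.

Let $\{\phi^a\}$ be the basis dual to $\{\phi_a\}$, and put
\[
\Phi(s)=s^{-2}1+s^{-1}\bt(-1/s)+\hbar\sum_{j,a}s^j\phi^a\frac{\partial}{\partial t_j^a}.
\]
Then $s\Phi(s)$ is the quantization of the general point
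$\bt(\zeta)-\zeta+\sum_jp_j(-\zeta)^{-j-1}$ of the loop space. Multiply the $k$-th
constraint by $\nu^k/k!$ and sum over $k$. By \eqref{eqn:Omega}, the expression
\[
\res\,(s-\nu)L_\nu(-s)\Big[\cD^{-1}\,{:}\Phi(s)\otimes\Phi(\nu-s){:}\,\cD\Big]
\]
is independent of $\bt$, as a power series in $\nu$.

Take the coefficient of $\hbar^g$, and differentiate at $\bt=0$ in the
directions $a_i/(1-s_i\zeta)$ for $i=1,\dots,n$. The bracket becomes
$U^Z_{g,n}(s,\nu-s;\bs)$, paired with the $a_i$. Indeed, the first two terms of
$\Phi$ produce exactly the unstable terms $s^{-2}$ and $1/(s+s_i)$. For a fixed
curve class the resulting residue is a polynomial in $\nu$ and $\bs$, so it
vanishes identically. Now apply \eqref{eqn:KL}.
\end{proof}

\subsection{Virtual localization}
Call an irreducible component of a $T$-fixed stable map \emph{moving} if it is
not mapped into $X^T$. The cotangent weight at a marked point is nonzero exactly
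when the point lies on a moving component.

Fix $Z$, a subset $J\subset\{1,\dots,n\}$ and an integer $h\geq0$. Consider
$T$-fixed stable maps to $X$, possibly disconnected or empty, marked by $J$ and
by $h$ further points called \emph{flags}. We require that every flag lies on a
moving component and maps to $Z$, and that every connected component contains a
flag. For fixed numerical data, such maps form a union $\cR$ of connected
components of the fixed locus. Let
$[\cR]=[\cR]^{\mathrm{vir}}/e_T(N^{\mathrm{vir}})$, and let $\beta_\cR$ be the
curve class. For a flag $f$ put $t_f=-1/\psi_f$. This class is a nonzero number
plus a nilpotent class.

\begin{lma}\label{lma:cut}
Let $\tau=0$. The restriction of the first two slots of $U_{g,n}(s,s';\bs)$ to
$Z\times Z$ equals
\begin{equation}\label{eqn:cut}
\sum_{I\sqcup J,\,h,\,\cR}\frac{Q^{\beta_\cR}}{h!}\int_{[\cR]}
\Big(\prod_{f=1}^ht_f\,\ev_f^*\Big)U^Z_{g',|I|+h}(s,s';s_I,t_1,\dots,t_h)
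\prod_{j\in J}\frac{(\ev_j^*\otimes1)\Delta}{1-s_j\psi_j}.
\end{equation}
Here $\ev_f^*$ acts on the slot of $t_f$. The genus is $g'=g-h+\chi(\cO_R)$,
where $R$ is a domain curve of $\cR$.
\end{lma}

\begin{proof}
Let $p$ and $p'$ be the points carrying $s$ and $s'$. By \eqref{eqn:U},
$U_{g,n}$ is the sum over all possibly disconnected domains which become
connected of genus $g$ when $p$ and $p'$ are identified. The same description
holds for $U^Z$.

Consider a fixed stable map which sends $p$ and $p'$ to $Z$. Its \emph{core} is
the union of the connected components of the preimage of $Z$ that contain $p$ or
$p'$. Remove the core, and place flags at the points where it was attached. What
remains is a point of some $\cR$. Let $I$ be the set of the other markings on
the core.

Suppose first that a connected component of the core is a curve. It is then a
stable map to $Z$. Its attaching nodes have nonzero smoothing weight, so they
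persist in the fixed locus. By the normalization sequence, the fixed part of the
obstruction theory is that of the fibre product over $Z$ of the two sides. The
moving part contributes the twisting class of the core, the class
$e_T(N^{\mathrm{vir}})^{-1}$ of $\cR$, and a factor
\[
\frac{e_T(N_Z)}{-\psi_f-\psi}=e_T(N_Z)\,\frac{t_f}{1-t_f\psi}
\]
at each attaching node. The diagonal of $Z$ multiplied by $e_T(N_Z)$ is the
$Z$-component of $\Delta$. So these configurations give the stable terms of
$F^Z$ in \eqref{eqn:cut}.

Otherwise the component is a single point, say $p$, which is itself a flag $f$.
It contributes
\[
\frac1{1-s\psi_f}=\frac{t_f}{s+t_f}.
\]
This is $t_f$ times the unstable term of $F^Z_{0,2}(s,t_f)$. The remaining
unstable terms of $F^Z$ involve no flag, and they match the unstable terms of
$F$.

For given $I$ and $\cR$, the possible cores are exactly those which become
connected of genus $g'$ when $p$ and $p'$ are identified. Their sum is
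$U^Z_{g',|I|+h}$. The factor $1/h!$ removes the labelling of the flags.
\end{proof}

The proof never cuts a node between two moving components. This is why we need
no assumption on the one-dimensional orbits.

\begin{prop}\label{prop:infinity}
Under the hypothesis of Theorem \ref{thm:A}, for all $g,n\geq0$ and
$\nu\in\bZ\setminus\{0\}$,
\[
\res K_\nu(s)\big[U_{g,n}(s,\nu-s;\bs)\big]=0 .
\]
\end{prop}

\begin{proof}
First let $\tau=0$ and $n\geq1$. Then $|I|+h\geq1$ in every term of
\eqref{eqn:cut}. For a fixed curve class, \eqref{eqn:cut} is a finite linear
combination of values of the $U^Z$ and of their derivatives in the $t_f$. The
coefficients are independent of $s$ and $s'$. The operator $K_\nu$ preserves
each $H^*(Z)$, so Proposition \ref{prop:twisted} gives the claim.

The Taylor coefficients of $U_{g,n}$ in $\tau$ are obtained from $U_{g,n+l}$ at
$\tau=0$ by setting $l$ variables to zero. This proves the claim for all $\tau$
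when $n\geq1$.

By the string equation, pairing the last slot of $U_{g,1}(s,s';0)$ with $1$
gives $(s+s')U_{g,0}(s,s')$. This also holds for the unstable terms. Since
$s+s'=\nu\neq0$, the case $n=0$ follows.
\end{proof}

\subsection{Shift operators and cancellation of poles}
The functions $F_{g,n}$ have poles at rational values of $s$, which are in
general unbounded as the degree grows. We now show that the poles outside
$[0,\nu]$ cancel between the fixed components. Define
\begin{equation}\label{eqn:B}
\cB_\nu(s)[a\otimes b]=\big(\cS(s)a,\;K_\nu(s)\,\cS(\nu-s)b\big).
\end{equation}

\begin{prop}\label{prop:poles}
For $\nu\in\bZ$, the form $\cB_\nu(s)$ is holomorphic on $\bC\setminus[0,\nu]$.
\end{prop}

\begin{proof}
By the first equation in \eqref{eqn:QDE}, $\cS$ is obtained from $\cS|_{\tau=0}$
by multiplying on the right by a series whose coefficients are polynomials in
$s$. So we may assume $\tau=0$. Let $S(z,\lambda,Q)$ be the operator on
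$H^*(X^T)$ obtained from $\cS$ by restoring $\lambda$, so that
$\cS(s)=S(1/s,1,Q)$.

\smallskip\noindent\emph{Step 1: sections of the Seidel space.}
Let $E_\nu\to\bP^1$ be the bundle with fibre $X$ associated to the $T$-bundle
$\cO(\nu)^\times$. The torus $\hat T=T\times\bC^*$ acts on it, with tangent
weight $z$ at $0\in\bP^1$. It acts on the fibres over $0$ and $\infty$ through
the characters $\lambda$ and $\lambda-\nu z$.

Let $\cE_\nu(a,b;Q)$ be the generating function of genus zero two-point
invariants of $E_\nu$ in section classes. The insertions $a$ and $b$ are pushed
forward from the fibres over $0$ and $\infty$. As localized classes they have
poles only along $\lambda=0$ and $\lambda=\nu z$. At $\lambda=1$ and $z=1/s$ we
have
\begin{equation}\label{eqn:Seidel}
\cE_\nu(a,b;Q)=\big(S(z,1,Q)a,\;Q^{\nu\sigma}A_\nu(s)\,S(-z,r,Q)b\big).
\end{equation}
This is the localization computation of \cite[Theorem 3.14]{Ir}, which only uses
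properness of the $\hat T$-fixed loci. Indeed, a fixed map is a constant section
through some $Z$, of class $\nu\sigma_Z$, with trees attached over $0$ and
$\infty$. The trees give the two $S$-operators. The normal directions of the
section give $\prod_x\prod_{k=0}^{\nu w}(x-kz)^{-1}=A_\nu/e_T(N_Z)$.

Each coefficient of $\cE_\nu$ is a rational function of $s$ with rational poles.
We claim that these poles lie in $[0,\nu]$. Take $s_0\in\bQ\setminus[0,\nu]$, and
let $T'\subset\hat T$ be the subtorus on which $\lambda=s_0z$. The morphism
$X\to V$ induces a projective morphism from $E_\nu$ to the vector bundle
$\bigoplus_w\cO(\nu w)$, where $w$ runs over the weights of $V$. It sends a
$T'$-fixed stable map in a section class to a $T'$-invariant section.

The weights on the space of sections are $z(ws_0-k)$ with $0\leq k\leq\nu w$.
They are nonzero, because $w\neq0$ and $k/w\in[0,\nu]$. So the section is zero,
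and the $T'$-fixed locus of each moduli space is proper. Localize with respect
to $T'$, keeping the $\hat T$-action. All normal weights are nonzero on $T'$, so
there is no pole at $s_0$. This proves the claim.

\smallskip\noindent\emph{Step 2: restoring $\lambda$.}
Let $Q_t$ denote the substitution $Q^\beta\mapsto t^{\langle c,\beta\rangle}Q^\beta$.
The virtual dimension formula gives
\[
S(tz,t\lambda,Q_t)=t^{-P}S(z,\lambda,Q)\,t^{P}.
\]
We may use $P$ in place of half the degree, because $S$ is given by algebraic
correspondences on $X^T$ and hence preserves $p-q$. Since $-z/r=1/(\nu-s)$, we get
\begin{equation}\label{eqn:homog}
S(-z,r,Q_r)\,r^{-P}=r^{-P}\cS(\nu-s).
\end{equation}

\smallskip\noindent\emph{Step 3: restoring $Q$.}
Let $Y(u,s)$ be the solution of $\partial_uY=s\,Y\circ(c\,\star)|_{Q_{e^u}}$ with
$Y(0,s)=1$. The coefficients of $Y$ and $Y^{-1}$ are entire in $(u,s)$. The
second equation in \eqref{eqn:QDE} gives $e^{usc}S(z,1,Q_{e^u})=\cS(s)Y(u,s)$.
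Hence
\begin{equation}\label{eqn:transport}
S(z,1,Q_r)\,Y(\log r,s)^{-1}=r^{-sc}\cS(s).
\end{equation}

Replace $Q$ by $Q_r$ in \eqref{eqn:Seidel}. This multiplies $Q^{\nu\sigma}$ by
$r^{\nu\kappa}$. Multiplication by $r^{-sc}$ is self-adjoint, so
\eqref{eqn:homog} and \eqref{eqn:transport} give
\[
\cB_\nu(s)[a\otimes b]
=s\,r^{\frac{d+1}2}\,\cE_\nu\big(Y(\log r,s)^{-1}a,\;r^{-P}b;\;Q_r\big).
\]
The right side is holomorphic on $\bC\setminus[0,\nu]$ by Step 1.
\end{proof}

\subsection{The loop equations}

\begin{theorem}\label{thm:loop}
Assume the hypothesis of Theorem \ref{thm:A}. Let $\nu\neq0$ be an integer and
let $\bs$ be generic. On $\bC\setminus[0,\nu]$, the function
$K_\nu(s)[U_{g,n}(s,\nu-s;\bs)]$ has at most simple poles at the points
$-s_i,\ \nu+s_i$, and no other poles. Equation \eqref{eqn:main} holds.
\end{theorem}

\begin{proof}
Substitute \eqref{eqn:KM} in \eqref{eqn:U}. The function then depends on $s$ only
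through $\cB_\nu(s)$ and the tensors $\omega$. The stable $\omega$ are
polynomials, and $\omega_{0,1}$ contributes poles only at $0$ and $\nu$. So
Proposition \ref{prop:poles} gives the first statement.

The pole at $-s_i$ comes from the term which contains $F_{0,2}(s,s_i)$. This
factor has residue $\Delta$, by the last equation in \eqref{eqn:QDE}. So the
residue of our function at $-s_i$ is
$K_\nu^{(i)}(-s_i)F_{g,n}(\dots,s_i+\nu,\dots)$.

By Lemma \ref{lma:kernel} and the symmetry of $U_{g,n}$, the form
$K_\nu[U_{g,n}]\,ds$ is invariant under $s\mapsto\nu-s$. Hence the residue at
$\nu+s_i$ is the same. The integral over a large circle vanishes by Proposition
\ref{prop:infinity}. Shrinking the circle to a loop around $[0,\nu]$ gives
\eqref{eqn:main}.
\end{proof}

Together with Lemma \ref{lma:kernel}, this proves Theorem \ref{thm:A}.

\begin{example}
For a point, $K_\nu=\sqrt{s(s-\nu)}$, and \eqref{eqn:main} is a generating
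function form of the Witten--Kontsevich theorem. For $X=\bC^d$ it is a closed
recursion for $d$-fold Hodge integrals.

Take $X=\bC$ with weight $1$ and $\tau=0$. Then $F_{1,1}(s)=\alpha s-\alpha'$,
where $\alpha$ and $\alpha'$ are the integrals of $\psi_1$ and of the Hodge class
over $\overline{\mathcal M}_{1,1}$. We have
\[
K_1=e\Big(s-\frac12-\frac1{24s}+\cdots\Big),\qquad
K_2=e^2\Big(s-1-\frac1{3s}+\cdots\Big).
\]
The equations with $(g,n)=(1,0)$ and $\nu=1,2$ read
$3\alpha-2\alpha'=\frac1{24}$ and $6\alpha-2\alpha'=\frac16$. They give
$\alpha=\alpha'=\frac1{24}$.
\end{example}

\begin{example}
Let $X=\bP^1$, with weight $1$ at $0$ and weight $-1$ at $\infty$. Up to an
overall Novikov monomial,
\[
K_1[a\otimes b]=s\,\big(Q\,r^{1-s}a|_0\,b|_0+r^{s}a|_\infty\,b|_\infty\big).
\]
At $\tau=0$, the restrictions of $\cS(s)1$ to the two fixed points are
$\sum_kQ^ks^{2k}/\big(k!\prod_{j=1}^k(j\pm s)\big)$. In the coefficient of $Q^2$
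in $s^{-1}\cB_1[1\otimes1]$, the two fixed points have residues $4$ and $-4$ at
$s=-1$. These cancel, as Proposition \ref{prop:poles} requires.
\end{example}

\begin{example}
Suppose that $c_1^T(X)=0$ and $d$ is odd, as for a Calabi--Yau threefold or
fivefold with a volume preserving action. Then $K_\nu$ is rational. So the
integral in \eqref{eqn:main} is a finite sum of residues at rational points of
$[0,\nu]$.
\end{example}

\section{Topological recursion}
In this section $X^T$ is finite, so Theorem \ref{thm:A} holds by \cite{Ko}. Let
$\Lambda=\bC[[Q,\tau]]$. Let $\bK$ be the field generated by $\Lambda$ and the
monomials $Q^{\sigma_Z}$.

\subsection{Expansion at infinity}
The following factorization is due to Givental \cite{Gi01}. We recall the
argument.

\begin{lma}\label{lma:R}
For each fixed point $Z$ there are $u_Z\in\Lambda$ and a linear map
$R_Z:H\to\Lambda[[1/s]]$ such that, after expansion at $s=\infty$,
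\[
(\cS(s)a)|_Z=e^{u_Zs}R_Z(a;s).
\]
Moreover $u_Z\equiv\tau|_Z$ modulo $Q$, and $R_Z(a;s)\equiv a|_Z$ modulo
$(Q,\tau)$.
\end{lma}

\begin{proof}
Apply the cutting argument of Lemma \ref{lma:cut} to $F_{0,1}$. In genus zero,
each connected component of the remainder has one flag, and the twisting only
rescales the pairing. So $sF_{0,1}|_Z$ lies on the Lagrangian cone of a point.
Its descendant input is congruent to $\tau|_Z$ modulo $Q$. That cone is ruled by
the spaces $s^{-1}e^{us}\Lambda[[1/s]]$ \cite{Gi04}. Since
$s^2F_{0,1}=\cS(s)1$, this proves the factorization for $a=1$.

For general $a$, use $\cS(s)a=s^{-1}\partial_a(\cS(s)1)$. The last congruence
holds because $\cS\equiv1$ modulo $(Q,\tau)$.
\end{proof}

\subsection{The recursion}
For $m\geq0$ and a polynomial $p\in(H\otimes\bK)[s]$ of degree at most $m$,
define
\[
\cT_m(p)=\Big(\res\,s^{-2}\cB_\nu(s)\big[1\otimes p(\nu-s)\big]\Big)_{1\leq\nu\leq|X^T|(m+1)} .
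\]
The source and the target of $\cT_m$ have the same dimension over $\bK$.

\begin{theorem}\label{thm:TR}
Every $\cT_m$ is invertible. For $2g-1+n>0$ and $m=3g-2+n$,
\begin{multline}\label{eqn:TR}
\omega_{g,n+1}(\,\cdot\,,\bs)=-\frac12\,\cT_m^{-1}\Big(\res\,\cB_\nu(s)\Big[
\omega_{g-1,n+2}(s,\nu-s,\bs)\\
+{\sum}'\,\omega_{g_1,|I|+1}(s,s_I)\otimes\omega_{g_2,|J|+1}(\nu-s,s_J)\Big]\Big)_\nu .
\end{multline}
The sum is the one in \eqref{eqn:U}, without the terms containing
$\omega_{0,1}$. If the classes $\sigma_Z$ are distinct, the same holds after any
substitution $\tau=\tau(Q)$ with $\tau(0)=0$.
\end{theorem}

\begin{proof}
Suppose that $p\neq0$ has degree $k\leq m$ and leading coefficient $p_k$. We may
assume that its coefficients lie in $H\otimes\Lambda$. Put
$b_Z(s)=\prod_xb(sw)$. For a fixed point, \eqref{eqn:KL} reads
\[
K_\nu(s)|_Z=(Q^{\sigma_Z}/C_Z)^\nu\,s\,r^{1/2}\,\frac{b_Z(-s)}{b_Z(\nu-s)}.
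\]
Put $\xi_Z=Q^{\sigma_Z}e^{u_Z}/C_Z$. By Lemma \ref{lma:R}, the $\nu$-th entry of
$\cT_m(p)$ is $\sum_Z\xi_Z^\nu\,\varphi_Z(\nu)$, where
\begin{gather*}
\varphi_Z(\nu)=\res\,s^{-1}r^{1/2}f_Z(s)\,h_Z(\nu-s),\\
f_Z(s)=\frac{b_Z(-s)R_Z(1;s)}{e_T(N_Z)},\qquad
h_Z(s)=\frac{R_Z(p(s);s)}{b_Z(s)} .
\end{gather*}
Here $f_Z$ is an invertible power series in $1/s$, and
$h_Z=R_Z(p_k;\infty)s^k+O(s^{k-1})$. Neither depends on $\nu$.

For $i\geq0$ and $j\in\bZ$, the relation $\nu-s=-sr$ gives
\[
\res\,s^{-1-i}r^{1/2}(\nu-s)^j=
\begin{cases}(-1)^i\binom{j+1/2}{j-i}\nu^{j-i},&j\geq i,\\ 0,&j<i.\end{cases}
\]
So $\varphi_Z$ is a polynomial in $\nu$ of degree at most $k$. Its coefficient of
$\nu^k$ is $\binom{k+1/2}{k}f_Z(\infty)R_Z(p_k;\infty)$. By the last congruence
in Lemma \ref{lma:R}, the functionals $R_Z(\,\cdot\,;\infty)$ form a basis of the
dual of $H\otimes\bK$. Hence some $\varphi_Z$ is nonzero.

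The elements $\xi_Z\in\bK$ are nonzero. They are distinct because
$u_Z\equiv\tau|_Z$. After a substitution $\tau=\tau(Q)$ they remain distinct if
the $\sigma_Z$ are distinct. Therefore $\sum_Z\xi_Z^\nu\varphi_Z(\nu)$ is a
nonzero sequence. It satisfies the linear recurrence with characteristic
polynomial $\prod_Z(\xi-\xi_Z)^{m+1}$, so it cannot vanish at $|X^T|(m+1)$
consecutive integers. Thus $\cT_m$ is injective, and hence invertible.

Now substitute \eqref{eqn:KM} in Proposition \ref{prop:infinity}, and cancel the
operators $\cS(s_i)$. By Lemma \ref{lma:kernel}, the two terms which contain
$\omega_{0,1}$ have equal residues. Together they give the $\nu$-th entry of
$2\cT_m(\omega_{g,n+1})$. This proves \eqref{eqn:TR}.
\end{proof}

The right side of \eqref{eqn:TR} involves only smaller values of $2g-2+n$. The
form $\cB_\nu$ is determined by $\cS$ and the classical data in \eqref{eqn:K}.
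This proves Theorem \ref{thm:B}. The series $u_Z$ and $R_Z$ occur in the proof,
but not in the recursion itself.

\section{Mirror Symmetry}
Let $X$ be a projective toric manifold, with primitive ray generators
$b_1,\dots,b_M\in\bZ^d$ and toric divisors $D_1,\dots,D_M$. Let $v\in\bZ^d$ be
primitive and not in the linear span of any $(d-1)$-dimensional cone. We let $T$
act through $v$.

The fixed points $Z$ correspond to the maximal cones, and we write $j\in Z$ if
$b_j$ lies in the cone of $Z$. The weights at $Z$ are defined by
$v=\sum_{j\in Z}w_j^Zb_j$, and we put $w^Z_j=0$ for $j\notin Z$. Thus
$D_j|_Z=w_j^Z$. We introduce variables $a_j$ by
$Q^\beta=\prod_ja_j^{\langle D_j,\beta\rangle}$. Then
$Q^{\sigma_Z}=\prod_ja_j^{w_j^Z}$, so the classes $\sigma_Z$ are distinct. Define
\[
\sd_Z(s)=\prod_{j\in Z}\frac{(sa_j)^{sw_j^Z}}{\Gamma(1+sw_j^Z)} .
\]

\subsection{Equivariant open Gromov--Witten invariants}\label{sec:open}
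Let $L\subset X$ be an interior fibre of the moment map. For
$\mu\in\bZ\setminus\{0\}$, let $Z(\mu)$ be the fixed point whose cone contains
$\mu v$. Each $S^1$-orbit in $L$, traversed $\mu$ times, bounds an invariant
holomorphic disc centred at $Z(\mu)$. We constrain each boundary circle to meet a
given orbit. This selects one disc, which has $|\mu|$ automorphisms.

In the $j$-th coordinate at $Z(\mu)$, the moving deformations of the disc have
weights $k/\mu$ for $1\leq k\leq\mu w_j$, as in \cite{KL}. The node at the centre
contributes $(1/\mu-\psi)^{-1}$. We weight the disc by $\prod_ja_j^{\mu w_j}$.
With a choice of orientation, its total contribution is the insertion
$\sd_{Z(\mu)}(\mu)\,[Z(\mu)]/(1-\mu\psi)$. We take the resulting fixed locus
formula as the definition.

\begin{defn}\label{def:open}
For $2g-2+n>0$ and $\vec\mu\in(\bZ\setminus\{0\})^n$, put
\[
N_{g,\vec\mu}=\prod_{i=1}^n\sd_{Z(\mu_i)}(\mu_i)\cdot
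F_{g,n}(\mu_1,\dots,\mu_n)\big|_{Z(\mu_1)\times\cdots\times Z(\mu_n)} .
\]
\end{defn}

All weights at $Z(\mu)$ have the sign of $\mu$. So the poles of the corresponding
component of $F_{g,n}$ or $\cS$ have the opposite sign, and the evaluation makes
sense. For $X=\bP^1$ and $a_1=a_2=1$, this is the open/descendant formula of
\cite[Section 3.5]{LYZ} with $m=r=1$.

\subsection{Periods of the mirror}
The mirror superpotential is $W=\sum_jW_j$, where $W_j=a_jy^{b_j}$ and
$y\in(\bC^*)^d$. Let $\mathcal G$ be the space of series
$\sum_\beta Q^\beta f_\beta$ over effective classes, where each $f_\beta$ is a
polynomial in $s^{-1},W_1,\dots,W_M$.

For $f\in\mathcal G$, the period $\Pi_Z(f;s)$ is the integral of
$f\,e^{sW}y^{-sv}\,dy/((2\pi\ii)^dy)$ over a product of Hankel contours in the
coordinates $W_j$, $j\in Z$. The factors $e^{sW_j}$ with $j\notin Z$ are expanded
in power series. Explicitly, we define it by linearity and
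\begin{equation}\label{eqn:period}
\Pi_Z\Big(\prod_jW_j^{n_j};s\Big)=
\sum_{\substack{\beta\in\bZ^M\\ \sum\beta_jb_j=0}}\ \prod_{j=1}^M
\frac{a_j^{n_j}\,(sa_j)^{sw^Z_j+\beta_j-n_j}}{\Gamma(1+sw^Z_j+\beta_j-n_j)} .
\end{equation}
The normalized period $\pi(f)$ is the $H$-valued series with
$\pi(f)|_Z=\Pi_Z(f;s)/\sd_Z(s)$. Its coefficients are rational in $s$. We identify
two elements of $\mathcal G$ if they have the same periods.

The series $\pi(1)$ is the equivariant $I$-function. The genus zero mirror
theorem \cite{Gi98,Br}, \cite[Section 1]{Ir} says that
\[
\pi(1)=\cS(s)|_{\tau=\tau(Q)}\,\Upsilon
\]
for some $\Upsilon\in H[s^{-1}][[Q]]$ and a mirror map $\tau(Q)$ with
$\tau(0)=0$. From now on we set $\tau=\tau(Q)$.

\begin{lma}\label{lma:theta}
For each $\phi\in H$ there is a unique $\theta_\phi\in\mathcal G$ with
$\pi(\theta_\phi)=\phi+O(s)$ as $s\to0$. It satisfies
$\pi(\theta_\phi)=\cS(s)\phi$.
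\end{lma}

\begin{proof}
Put $\nabla_j=D_j+s^{-1}a_j\partial_{a_j}$. By \eqref{eqn:period},
\[
\pi\Big(\prod_jW_j^{n_j}\Big)=\prod_j\prod_{k=0}^{n_j-1}(\nabla_j-k/s)\,\pi(1).
\]
By \eqref{eqn:QDE}, the operators $\nabla_j$ preserve $\cS\cdot H[s^{-1}][[Q]]$.
So $\cS^{-1}\pi$ maps $\mathcal G$ to $H[s^{-1}][[Q]]$. This map is surjective
modulo $Q$, because the $D_j$ generate $H$. Hence it is surjective.

Finally, $\cS=1+O(s)$. So $\phi$ is the only $h\in H[s^{-1}][[Q]]$ with
$\cS h=\phi+O(s)$.
\end{proof}

The mirror map is recovered from $\pi(\theta_1)=1+s\,\tau(Q)+O(s^2)$.

\subsection{The B-model loop equations}\label{sec:Bmodel}
For $f,f'\in\mathcal G$, define
\[
\check\cB_\nu(s)[f\otimes f']=(2\pi\ii)^d\,s^{d+1}r^{\frac{d+1}2}\sum_Z
\frac{\Pi_Z(f;s)\,\Pi_Z(f';\nu-s)}{\prod_{j\in Z}\big(e^{2\pi\ii sw_j^Z}-1\big)},
\]
where $\log(\nu-s)=\log s+\log r-\pi\ii$. Let $1_Z\in H$ be the idempotent of $Z$.
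The initial data are
\[
\check\omega_{0,1}=s_1^{-2}\theta_1,\qquad
\check\omega_{0,2}=\frac1{s_1+s_2}\sum_Z\Big(\prod_{j\in Z}w_j^Z\Big)\,
\theta_{1_Z}\otimes\theta_{1_Z}.
\]
The $i$-th tensor factor is a function of $(y_i,s_i)$.

For $2g-2+n>0$, we require $\check\omega_{g,n}$ to be a combination of the tensors
$\theta_{\phi_1}\otimes\cdots\otimes\theta_{\phi_n}$ with coefficients in
$\bK[\bs]$. Let $\check U_{g,n}$ be the expression \eqref{eqn:U} formed from the
$\check\omega$. The \emph{B-model loop equations} are
\begin{equation}\label{eqn:Bloop}
\res\,\check\cB_\nu(s)\big[\check U_{g,n}(s,\nu-s;\bs)\big]=0,
\qquad g,n\geq0,\quad \nu\geq1 .
\end{equation}
No Gromov--Witten invariant enters these definitions.

\subsection{All genus open and descendant mirror symmetry}

\begin{theorem}\label{thm:mirror}
The equations \eqref{eqn:Bloop} have a unique solution. For all $g\geq0$,
$n\geq1$ and all fixed points $Z_1,\dots,Z_n$,
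\begin{equation}\label{eqn:descMS}
(\Pi_{Z_1}\otimes\cdots\otimes\Pi_{Z_n})(\check\omega_{g,n})
=\prod_{i=1}^n\sd_{Z_i}(s_i)\cdot F_{g,n}(\bs)\big|_{Z_1\times\cdots\times Z_n}.
\end{equation}
For $2g-2+n>0$, integration over the tori $|y_i|=1$ gives
\begin{equation}\label{eqn:openMS}
N_{g,\vec\mu}=\oint\cdots\oint\check\omega_{g,n}\big|_{s_i=\mu_i}
\prod_{i=1}^n e^{\mu_iW(y_i)}\,y_i^{-\mu_iv}\,\frac{dy_i}{(2\pi\ii)^dy_i}.
\end{equation}
\end{theorem}

\begin{proof}
For an integer $w$, the reflection formula gives
\[
\frac1{\Gamma(1+sw)\,\Gamma(1+(\nu-s)w)}
=\frac{\sin\pi sw}{\pi sw}\,(-s)^{-\nu w}\prod_{k=1}^{\nu w}\Big(w-\frac ks\Big)^{-1}.
\]
With our choice of logarithm,
$s^{sw}(\nu-s)^{(\nu-s)w}=e^{\pi\ii sw}(-s)^{\nu w}r^{(\nu-s)w}$. Therefore
\[
\sd_Z(s)\,\sd_Z(\nu-s)=Q^{\nu\sigma_Z}\,A_\nu(s)|_Z\;r^{(\nu-s)\kappa_Z}
\prod_{j\in Z}\frac{e^{2\pi\ii sw_j^Z}-1}{2\pi\ii sw_j^Z}.
\]
At a fixed point we have $c=\kappa_Z$ and $P=0$. Comparing with \eqref{eqn:K}
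gives
\[
\check\cB_\nu(s)[f\otimes f']=\big(\pi(f)(s),\;K_\nu(s)\,\pi(f')(\nu-s)\big).
\]

By Lemma \ref{lma:theta}, the map $\phi\mapsto\theta_\phi$ therefore identifies
$\cB_\nu$ with $\check\cB_\nu$. It also identifies $\omega_{0,1}$ and
$\omega_{0,2}$ with the initial data. By Proposition \ref{prop:infinity}, the
images of the $\omega_{g,n}$ solve \eqref{eqn:Bloop}. The classes $\sigma_Z$ are
distinct, so every $\cT_m$ is injective by Theorem \ref{thm:TR}. Induction on
$2g-2+n$ shows that there is no other solution. Equation \eqref{eqn:descMS} now
follows from \eqref{eqn:KM} and Lemma \ref{lma:theta}.

Finally, set $s=\mu$ in \eqref{eqn:period}, and put $k_j=\mu w_j^Z+\beta_j-n_j$.
Only the terms with all $k_j\geq0$ survive. The sum runs over all such $k$ with
$\sum_j(k_j+n_j)b_j=\mu v$, and its general term is
$\prod_ja_j^{n_j}(\mu a_j)^{k_j}/k_j!$. This sum is the constant term of
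$\prod_jW_j^{n_j}\,e^{\mu W}y^{-\mu v}$. So $\Pi_{Z(\mu)}(f;\mu)$ is the integral
over the compact torus. Taking $Z_i=Z(\mu_i)$ and $s_i=\mu_i$ in
\eqref{eqn:descMS} gives \eqref{eqn:openMS}.
\end{proof}

\end{document}
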